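\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mtheorem}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\bar\sigma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title[Nonlocal Gaussian double bubbles]{Equal double bubbles for fractional Gaussian perimeter and noise stability near the local limit}
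\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, among the partitions of Gauss space into three sets of equal measure, three sectors of $120^\circ$ are the only minimisers of the fractional Gaussian $s$-perimeter for $s$ close to $1$, and the only maximisers of noise stability for correlations close to $1$. The thresholds are independent of the dimension. The second statement is the Standard Simplex Conjecture for three sets in the low noise regime. The main tool is an explicit splitting of the Gaussian kernel, which also shows that the triple junction minimises the Euclidean fractional perimeter for every $s\in(0,1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fractional $s$-perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS} integrates the kernel $|x-y|^{-N-s}$ over the pairs of points separated by a set. After renormalisation it $\Gamma$-converges to the perimeter as $s\to1^-$, see \cite{ADM}. Its counterpart for the standard Gaussian measure $\gamma$ on $\R^N$ is
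\[
P^\gamma_s(E):=\int_0^\infty\frac{dt}{t^{1+s/2}}\int_Ed\gamma(x)\int_{E^c}M_t(x,y)\,d\gamma(y),
\]
where $M_t$ is the Mehler kernel. Carbotti, Cito, La Manna and Pallara \cite{CCLP} proved that $(1-s)P^\gamma_s$ $\Gamma$-converges to a dimension-free multiple of the Gaussian perimeter, and deduced the convergence of local minimisers. For one set the isoperimetric minimisers are known before passing to the limit. They are halfspaces for every $s$ by \cite{NPS}, and halfspaces are optimal even for each fixed $t$ by Borell's theorem \cite{Bo}.

The situation is different for a partition $\mathcal E=(E_1,E_2,E_3)$. Let $X,Y$ be standard Gaussian vectors with correlation $\rho$. The \emph{noise sensitivity} $\cN_\rho(\mathcal E)$ is the probability that $X$ and $Y$ belong to different sets, and $1-\cN_\rho(\mathcal E)$ is the \emph{noise stability}. We have
\begin{equation}\label{eq:sub}
\sum_{i=1}^3P^\gamma_s(E_i)=\int_0^\infty\cN_{e^{-t}}(\mathcal E)\,\frac{dt}{t^{1+s/2}}.
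\end{equation}
Fix unit vectors $a_1,a_2,a_3\in\R^2$ with zero sum and set
\[
C_i:=\{x\in\R^2:\ x\cdot a_i>x\cdot a_j\text{ for }j\ne i\},\qquad \mathcal Y:=(C_i\times\R^{N-2})_{i=1,2,3}.
\]
A partition is \emph{standard} if it is the image of $\mathcal Y$ under an orthogonal map, up to null sets. Milman and Neeman \cite{MN} proved that standard partitions are the only minimisers of the Gaussian perimeter among partitions into three sets of measure $1/3$.

The Standard Simplex Conjecture of Isaksson and Mossel \cite{IM} predicts, in the case of three sets of equal measure, that $\mathcal Y$ also minimises $\cN_\rho$ for every $\rho\in(0,1)$. It is the Gaussian form of the Plurality is Stablest Conjecture of \cite{KKMO}. The corresponding statement for unequal measures is false \cite{HMN}. For equal measures the conjecture has been proved for small $\rho$ by Heilman \cite{H14} and, uniformly in the dimension, by Heilman and Tarter \cite{HT}. The largest range of positive correlations available so far is $\rho\le2/5$, obtained by Heilman \cite{H26}.

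In this paper we settle the opposite regime. Here $\Gamma$-convergence says that minimisers approach a standard partition, and we show that they coincide with one.

\begin{mtheorem}[\textbf{Equal double bubbles}]
There exist $\rho_0,s_0\in(0,1)$ with the following property. For every $N\ge2$ and every measurable partition $\mathcal E$ of $\R^N$ with $\gamma(E_1)=\gamma(E_2)=\gamma(E_3)=1/3$ we have
\begin{equation}\label{eq:main1}
\cN_\rho(\mathcal E)\ge\cN_\rho(\mathcal Y)\qquad\text{for all }\rho\in[\rho_0,1)
\end{equation}
and
\begin{equation}\label{eq:main2}
\sum_{i=1}^3P^\gamma_s(E_i)\ge\sum_{i=1}^3P^\gamma_s(C_i\times\R^{N-2})\qquad\text{for all }s\in[s_0,1).
\end{equation}
In each of these inequalities, equality holds if and only if $\mathcal E$ is standard.
\end{mtheorem}

Through the reduction in \cite[Theorem 1.10]{IM}, used at fixed correlation as in \cite{H26}, inequality \eqref{eq:main1} gives Plurality is Stablest for three candidates and $\rho\ge\rho_0$. Our thresholds come from a compactness argument and are not explicit. We do not treat the range $2/5<\rho<\rho_0$, nor partitions into four or more sets.

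Inequality \eqref{eq:main1} is not a small perturbation of the theorem of Milman and Neeman. At distance $\sqrt{1-\rho}$ from the junction one sees a Euclidean nonlocal partition problem with no small parameter left. We solve this problem exactly, and the solution has a consequence of independent interest. Denote by $P_s(E;\Omega)$ the Euclidean $s$-perimeter of $E$ in $\Omega$.

\begin{theorem}[\textbf{Minimality of the triple junction}]\label{th:euclid}
Let $N\ge2$, $s\in(0,1)$, and let $\Omega\subset\R^N$ be a bounded open set. If a measurable partition $\mathcal E$ agrees with $\mathcal Y$ outside $\Omega$, then
\[
\sum_{i=1}^3P_s(E_i;\Omega)\ge\sum_{i=1}^3P_s(C_i\times\R^{N-2};\Omega),
\]
with equality only if $\mathcal E=\mathcal Y$ up to null sets.
\end{theorem}

Fractional clusters were studied by Colombo and Maggi \cite{CM}. Cesaroni and Novaga \cite{CN} identified the triple junction as the only singular minimal cone in the plane when $s$ is close to $1$. For the classical perimeter its minimality follows from the paired calibrations of Lawlor and Morgan \cite{LM}.

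The new ingredient is Lemma \ref{lem:split}. It writes the interaction energy of three sets as the sum of three anisotropic nonlocal perimeters and of a nonnegative quadratic form in the curl of $\sum_i\chi_{E_i}a_i$. The $i$-th perimeter only involves increments in $\pm C_i$, so that $C_i$ is calibrated for it in the sense of Cabr\'e \cite{Ca} and Pagliari \cite{Pa}. The curl vanishes for $\mathcal Y$, because the field is then the gradient of $\max_ix\cdot a_i$.

The paper is organised as follows. Section \ref{sec:prel} contains the tools. In Subsection \ref{ss:red} we prove a compactness result and reduce the problem to the plane by the translation argument of \cite{HT}. The splitting is constructed in Subsection \ref{ss:split}. In Subsection \ref{ss:dist} we estimate the distance from $\mathcal Y$, subdividing Gaussian arcs as in \cite{Le,KKO}. In Subsection \ref{ss:glue} we glue the splitting near the junction to a simpler calibration along the three half-lines. The Main Theorem is proved in Section \ref{sec:proof}, where it is reduced to a one-dimensional Poincar\'e inequality, and Theorem \ref{th:euclid} in Section \ref{sec:euclid}.

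\section{Notation and preliminary results}\label{sec:prel}

We use $\gamma$ for both the Gaussian measure and its density, and $\gamma_1$ in dimension one. Discs $B_r$ are centred at the origin. The letters $C,c$ denote positive absolute constants unless stated otherwise.

A partition is identified with a measurable map $f:\R^N\to\{1,2,3\}$, and $f_*$ corresponds to $\mathcal Y$. We set
\[
E_i:=f^{-1}(i),\qquad f_i:=\chi_{E_i},\qquad a_f:=\sum_if_ia_i,\qquad \bar f:=\int a_f\,d\gamma.
\]
The three measures are equal exactly when $\bar f=0$. For $\rho\in(0,1)$ we put
\[
\vartheta:=\arccos\rho,\qquad \sigma:=\sqrt{(1-\rho^2)/\rho},\qquad \bs:=\sqrt{2/\pi}\,\sigma.
\]
Then $\vartheta\le\sigma$, and $\vartheta/\sigma\to1$ as $\rho\to1$.

\subsection{Compactness and reduction to the plane}\label{ss:red}

Let $X,W$ be independent standard Gaussian vectors and $X_\tau:=X\cos\tau+W\sin\tau$. For every $\tau$ the pair $(X_\tau,X_{\tau+\vartheta})$ has correlation $\rho$. If $U_\rho u(x):=\E[u(X_\vartheta)\,|\,X=x]$, then
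\begin{equation}\label{eq:quad}
\cN_\rho(f)=\tfrac23\big(1-\langle a_f,U_\rho a_f\rangle_{L^2_\gamma}\big).
\end{equation}
A \emph{relaxed partition} is a triple of measurable functions $f_i\ge0$ with sum $1$, and for these we take \eqref{eq:quad} as a definition. Relaxed partitions form a convex weakly compact set in $L^2_\gamma$, in which partitions are weakly dense. Since $U_\rho$ is compact, $\cN_\rho$ is weakly continuous.

For $N=2$ let $\mathcal P(f):=\frac12\sum_i\int_{\mathcal FE_i}\gamma\,d\mathcal H^1$, where $\mathcal FE_i$ is the reduced boundary. We use three known results.
\begin{itemize}
\item[(K1)] If $\bar f=0$, then $\mathcal P(f)\ge\mathcal P(f_*)$, with equality only for standard partitions \cite{MN}.
\item[(K2)] $\cN_\rho(f_*)\le\sqrt{2/\pi}\,\vartheta\,\mathcal P(f_*)$. This is the inequality of Ledoux \cite{Le} applied to each $C_i$.
\item[(K3)] $\PP(X\in A,\ X_\tau\in A)\le\gamma(A)^{2/(1+\cos\tau)}$ for $0<\tau<\pi/2$. This is hypercontractivity, see \cite[Chapter 11]{OD}.
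\end{itemize}

\begin{lemma}[Compactness]\label{lem:comp}
Let $\rho_k\to1$ and let $f^k$ be partitions of $\R^2$ with $\bar f^k\to0$ and $\cN_{\rho_k}(f^k)\le\cN_{\rho_k}(f_*)+o(\sigma_k)$. Then a subsequence converges in measure to a standard partition.
\end{lemma}

\begin{proof}
Let $f$ be a weak limit of a subsequence. Dividing an arc into $p$ parts gives $\cN_{\cos p\vartheta}\le p\,\cN_{\cos\vartheta}$ on partitions. Choosing $p_k\vartheta_k\to\tau$ and using (K2), we get $\cN_{\cos\tau}(f)\le C\tau$. Letting $\tau\to0$ gives $|a_f|=1$ a.e. Hence $f$ is a partition and the convergence is strong.

For $v\in C_c^\infty(\R^2;\R^2)$ set $\Psi(x,w):=\tanh(v(x)\cdot w)$ and $\xi(x):=\E[W\Psi(x,W)]$. Every smooth compactly supported field with $|\xi|<\sqrt{2/\pi}$ arises in this way. Since the law of $(X,W)$ is rotation invariant,
\[
\frac1{\vartheta_k}\E|f^k_i(X_{\vartheta_k})-f^k_i(X)|\ge\frac1{\vartheta_k}\E\big[(f^k_i(X_{\vartheta_k})-f^k_i(X))\Psi(X,W)\big]\to-\int_{E_i}(\dv\xi-x\cdot\xi)\,d\gamma.
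\]
Taking the supremum over $\xi$ and summing over $i$, we find $\sqrt{2/\pi}\,\mathcal P(f)\le\liminf_k\cN_{\rho_k}(f^k)/\vartheta_k$. We conclude by (K2) and (K1).
\end{proof}

\begin{lemma}[Reduction to the plane]\label{lem:red}
Let $\nu\neq0$ be a finite measure on $(0,\bar\rho]$ with $\bar\rho<1$, and let $\Lambda\ge0$. The functional
\[
f\mapsto\int\cN_\rho(f)\,d\nu(\rho)+\Lambda|\bar f|^2
\]
attains its minimum on the relaxed partitions of $\R^N$, and every minimiser depends only on the orthogonal projection onto a plane.
\end{lemma}

\begin{proof}
Existence follows from weak continuity. If $f$ is a minimiser, $F:=a_f$ maximises $\langle F,\mathcal BF\rangle$, where $\mathcal BF:=\int U_\rho F\,d\nu-\frac32\Lambda\int F\,d\gamma$. On Hermite polynomials of degree $m\ge1$ the operator $\mathcal B$ has eigenvalue $\lambda_m=\int\rho^md\nu$, which is strictly decreasing in $m$.

The function $w:=\mathcal BF$ is smooth with bounded derivatives. The first order condition reads $F\cdot w=\mu(w)$ a.e., where $\mu(w):=\max_ia_i\cdot w$. For a.e.\ $x$ the nonnegative function $y\mapsto\mu(w(y))-F(x)\cdot w(y)$ vanishes and is differentiable at $x$. Therefore $\partial_1\mu(w)=F\cdot\partial_1w$ a.e.

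The vectors $e$ with $\int(x\cdot e)F\,d\gamma=0$ form a subspace of codimension at most two. It suffices to show that $F$ is constant in each such direction, and we may assume $e=e_1$. The function
\[
b(t,t'):=\langle F(\cdot+te_1),\mathcal BF(\cdot+t'e_1)\rangle
\]
is smooth, as one sees by moving the translations onto the Gaussian kernels. Let $F_\alpha$ be the H\'ermite coefficients of $F$; by assumption $F_{e_1}=0$. Mehler's formula gives
\[
\partial_t\partial_{t'}b(0,0)=\sum_{|\alpha|\ge2}\alpha_1\lambda_{|\alpha|-1}|F_\alpha|^2.
\]
On the other hand,
\begin{align*}
\partial_t^2b(0,0)=\int F\cdot\partial_1^2(w\gamma)\,dx
&=\int F\cdot\partial_1(\gamma\,\partial_1w)\,dx+\int\partial_1\big(\mu(w)\,\partial_1\gamma\big)\,dx\\
&=-\sum_{|\alpha|\ge2}\alpha_1\lambda_{|\alpha|}|F_\alpha|^2 .
\end{align*}
As $b(t,t)$ is maximal at $t=0$, the sum of these two derivatives is nonpositive. Hence $F_\alpha=0$ whenever $\alpha_1\ge1$.
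\end{proof}

From now on, and until the last part of Section \ref{sec:proof}, we work in $\R^2$.

\subsection{A splitting of the Gaussian kernel}\label{ss:split}

The letters $i,j,l$ used together denote a permutation of $1,2,3$. The \emph{arm} $\Gamma_{ij}:=\partial C_i\cap\partial C_j$ is the half-line spanned by $-a_l$. Its orthonormal coordinates are
\[
z:=-x\cdot a_l,\qquad n:=x\cdot(a_i-a_j)/\sqrt3 .
\]
The quadrants $\{z>0,\,n>0\}$ and $\{z>0,\,n<0\}$ lie in $C_i$ and $C_j$, respectively. The reflection $R_{ij}$ across the \emph{mirror} $\{n=0\}$ exchanges $a_i$ and $a_j$. A family of functions or measures indexed by the labels is \emph{equivariant} if it is unchanged when we apply $R_{ij}$ to all its variables and exchange the labels $i,j$.

Let $g_\sigma$ be the centred Gaussian density on $\R^2$ with covariance $\sigma^2\mathrm{Id}$. In this subsection and in the rest of the paper, except for Lemma \ref{lem:red}, $\partial_i$ is the derivative along $a_i$.

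\begin{lemma}[Splitting]\label{lem:split}
For every $\sigma>0$ there are an even Lipschitz function $\Phi$, invariant under the reflections $R_{ij}$, and an equivariant family of finite nonnegative even measures $\alpha_1,\alpha_2,\alpha_3$ such that:
\begin{itemize}
\item[(i)] $\Phi$ is positive definite, $|\Phi|\le C\sigma^2g_\sigma$ and $|\nabla\Phi|\le C\sigma g_\sigma$;
\item[(ii)] $g_\sigma=\partial_l^2\Phi+\alpha_i+\alpha_j$ in the sense of distributions;
\item[(iii)] $\alpha_i$ is concentrated on $C_i\cup(-C_i)$, and there $\alpha_i\ge c\,(1+|h|/\sigma)^{-2}g_\sigma(h)\,dh$;
\item[(iv)] $\int|h|^3d\alpha_i\le C\sigma^3$ and $\int_{C_i}h\,d\alpha_i=\frac{\bs}{2\sqrt3}\,a_i$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we assume $\sigma=1$, and we write $g=g_1$. With $\mu(h)=\max_ia_i\cdot h$, define
\begin{equation}\label{eq:Phi}
\Phi(h):=\frac{g(h)}2\int_0^\infty\!\!\int_0^\infty e^{-p\mu(h)-q\mu(-h)}\,e^{-(p^2+pq+q^2)/2}\,dp\,dq .
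\end{equation}
The symmetries and the two bounds in (i) are immediate.

\textbf{Step 1.} Positive definiteness. We have $\mu(h)+\mu(-h)=\frac12\sum_{i<j}|h\cdot(a_i-a_j)|$. So $e^{-q(\mu(h)+\mu(-h))}$ is a product of positive definite functions.

The cone $C_i$ is spanned by $-a_j$ and $-a_l$. Set $\xi_i:=\xi\cdot a_i$, so that $\sum_i\xi_i=0$. Integrating over the three cones gives
\[
\int e^{-\mu(h)-\mathrm i\xi\cdot h}\,dh=\frac{\sqrt3}2\sum_{j<l}\frac1{(\frac12-\mathrm i\xi_j)(\frac12-\mathrm i\xi_l)}=\frac{3\sqrt3}4\prod_m\frac1{\frac12-\mathrm i\xi_m}.
\]
The real part is positive, because $\operatorname{Re}\prod_m(\frac12+\mathrm i\xi_m)=\frac18+\frac14\sum_m\xi_m^2$. Hence $e^{-t\mu(h)}+e^{-t\mu(-h)}$ is positive definite for $t>0$. Pairing $(p,q)$ with $(q,p)$ in \eqref{eq:Phi} exhibits $\Phi$ as a mixture, over $p>q$, of the positive definite functions
\[
g(h)\,e^{-q(\mu(h)+\mu(-h))}\big(e^{-(p-q)\mu(h)}+e^{-(p-q)\mu(-h)}\big).
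\]

\textbf{Step 2.} The measures. Set $\alpha_l:=\frac12g+\partial_i\partial_j\Phi$. Since $\partial_i+\partial_j=-\partial_l$, (ii) holds. The mirrors cut the plane into six chambers. The function $\Phi$ is smooth up to the boundary in each of them, so $\alpha_l$ has a density in the chambers and a singular part on the mirrors.

By symmetry we only consider the chamber $Q$ spanned by $e:=a_1$ and $e':=-a_3$. It satisfies $Q\subset C_1\cap(-C_3)$, and $a_2=e'-e$. For $h\in Q$ formula \eqref{eq:Phi} becomes
\[
\Phi(h)=\frac12\int_0^\infty\!\!\int_0^\infty g(h+pe+qe')\,dp\,dq .
\]
Thus $\partial_e\partial_{e'}\Phi=g/2$, that is, $\alpha_2=0$ in $Q$. Moreover $\partial_{e'}\Phi=-\frac12\int_0^\infty g(h+pe)\,dp$, and $e-\frac12e'=\frac12(a_1-a_2)$. Therefore, in $Q$,
\begin{align*}
\alpha_1=g-\partial_{e'}^2\Phi&=\frac12\int_0^\infty(h+pe)\cdot(a_1-a_2)\,g(h+pe)\,dp\\
&\ge\frac34\,g(h)\int_0^\infty p\,e^{-p|h|-p^2/2}\,dp\ge\frac{c\,g(h)}{(1+|h|)^2}.
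\end{align*}
The same bound holds for $\alpha_3$ by symmetry.

On the ray $\R_+a_1$ the singular part of $\nabla^2\Phi$ is $2\partial_\nu\Phi\;\nu\otimes\nu\,\mathcal H^1$, where $\nu=\frac2{\sqrt3}(e'-\frac12e)$ points into $Q$. Since $\nu\perp a_1$, it contributes nothing to $\alpha_2$ and $\alpha_3$, and it contributes $-\frac32\partial_\nu\Phi\,\mathcal H^1$ to $\alpha_1$. This is nonnegative, because $|te+2pe'|\ge t+p$ and
\[
\big(\partial_{e'}-\tfrac12\partial_e\big)\Phi(te)=-\frac12\int_0^\infty\big[g(te+pe)-g(te+2pe')\big]\,dp\le0 .
\]
The other five rays are equivalent to this one, and (iii) follows.

\textbf{Step 3.} The moments. The formulas above show that $\alpha_i$ has Gaussian tails. By symmetry $\int_{C_i}h\,d\alpha_i=c_1a_i$ for some $c_1$. Integrate (ii) against $|h_n|$, where $h_n=h\cdot(a_i-a_j)/\sqrt3$. This function is constant along $a_l$, so the term with $\Phi$ drops out and $\sqrt{2/\pi}=2\sqrt3\,c_1$.
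\end{proof}

\subsection{Estimates on the distance from the standard partition}\label{ss:dist}

For a pair of points $(x,y)$ we always write $h:=y-x$. For a function $u$ we abbreviate $u=u(x)$ and $u'=u(y)$. The density of $(X,X_\vartheta)$ is
\begin{equation}\label{eq:G}
G(x,y)=\phi(x)\phi(y)\,g_\sigma(h),\qquad\phi(x)^2:=\frac1{2\pi\rho}\,e^{-|x|^2/(1+\rho)}.
\end{equation}

Let $D_j(x):=\max_ix\cdot(a_i-a_j)/\sqrt3$. This function vanishes exactly on $\overline{C_j}$, and on $C_i$ it is the distance from the mirror of $R_{ij}$. Given a partition $f$, we put $D(x):=D_{f(x)}(x)$ and
\[
\cD:=\{D>0\},\qquad\cD_\eta:=\{D\ge\eta\},\qquad\beta(A):=\int_A\min(D,1)\,d\gamma,\qquad\beta=\beta_f:=\beta(\R^2).
\]
Thus $\cD=\{f\ne f_*\}$ up to a null set. For $0<\eta\le1$ we have $\gamma(\cD_\eta)\le\beta/\eta$ and $\gamma(\cD\cap A)\le C\eta+\beta(A)/\eta$. In particular
\begin{equation}\label{eq:sqrt}
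\gamma(\cD\cap A)\le C\sqrt{\beta(A)}.
\end{equation}

A \emph{pair kernel} is a family $\mathsf R=(\mathsf R_{ij})_{1\le i,j\le3}$ with $\mathsf R_{ij}(x,y)=\mathsf R_{ji}(y,x)$. We set
\[
\mathsf R[f]:=\iint\mathsf R_{f(x)f(y)}(x,y)\,dx\,dy,
\]
and we denote by $\nabla_{\!h}^{\phantom{2}}\mathsf R$ the gradient in $x$ taken with $h$ \emph{fixed}. The next lemma says that symmetric functionals are stationary at $f_*$.

\begin{lemma}\label{lem:sym}
Let $f$ be a partition.
\begin{itemize}
\item[(i)] If $(\ell_i)$ is equivariant, $A$-Lipschitz and supported in $\overline B_1$, then $\big|\int(\ell_{f(x)}-\ell_{f_*(x)})(x)\,dx\big|\le CA\beta$.
\item[(ii)] Let $U$ be a centred disc or the plane, and $0<\tau\le1$. Let $\mathsf R$ be an equivariant pair kernel vanishing outside $U\times U$, with $|\mathsf R|+\tau|\nabla_{\!h}\mathsf R|\le Ae^{-|x|^2}g_\tau(h)$. Then $|\mathsf R[f]-\mathsf R[f_*]|\le CA\tau^{-1}\beta(U)$.
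\item[(iii)] $|\cN_\rho(f)-\cN_\rho(f_*)|\le C(1-\rho^2)^{-1/2}\beta$ for every $\rho\in(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in C_i$ and $j\ne i$ we have $\ell_j(x)-\ell_i(x)=\ell_i(R_{ij}x)-\ell_i(x)$ and $|R_{ij}x-x|=2D_j(x)$. This proves (i).

For (ii), expand the quadratic functional at $f_*$:
\[
\mathsf R[f]-\mathsf R[f_*]=2\int_U(\ell_f-\ell_{f_*})\,dx+O\Big(\iint_{\cD\times\cD}|\mathsf R|\Big),\qquad\ell_i(x):=\sum_j\int\mathsf R_{ij}(x,x+h)\chi_{C_j}(x+h)\,dh.
\]
Here $|\ell_i|+\tau|\nabla\ell_i|\le CAe^{-|x|^2}$, so the linear term is estimated as in (i). In the double integral we may restrict to $D(y)\le D(x)$, losing a factor $2$. Then $y$ lies within distance $D(x)$ of a mirror, and the integral in $y$ is at most $CAe^{-|x|^2}\min(1,D(x)/\tau)$.

The proof of (iii) is the same, with $\tau=\sqrt{1-\rho^2}$ and $\ell_i=\gamma\,(1-U_\rho\chi_{C_i})$. One uses $|\nabla U_\rho\chi_{C_i}|\le C/\tau$, and the fact that the conditional law of $X_\vartheta$ given $X$ is Gaussian with covariance $\tau^2\mathrm{Id}$.
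\end{proof}

We call $(x,y)$ an \emph{inversion} if $h\cdot(a_{f(y)}-a_{f(x)})<0$, and we denote by $\iota(x,y)$ the indicator of this event. The partition $f_*$ has no inversions. Comparing the three numbers $h\cdot a_i$, we see that
\begin{equation}\label{eq:inv}
\iota(x,y)=1\iff f(x)\ne f(y)\ \text{ and }\ \big(h\in C_{f(x)}\text{ or }-h\in C_{f(y)}\big).
\end{equation}
We measure the short inversions by
\[
\cI:=\iint_{\{|h|\le3\sigma(1+|x|)\}}\iota\,G\,dx\,dy .
\]

\begin{lemma}[Estimate near the junction]\label{lem:inner}
If $\sigma\le\eta\le10^{-2}$, then $\beta(B_\eta)\le C\eta^{2/3}(\beta+\cI/\sigma)$.
\end{lemma}

\begin{proof}
Let $T:=\eta^{1/3}$. Take $x=(z,n)\in B_\eta\cap C_i\cap E_j$, in the coordinates of $\Gamma_{ij}$, so that $D(x)=n$. For $h=(t,-v)$ with $T<t<2T$ and $0<v<n/2$, we have $h\in C_j$, $x+h\in B_1\cap C_i$ and $D_j(x+h)>v$. Moreover
\[
\frac n2\le\frac1T\int_T^{2T}\!\!\int_0^{n/2}\big[f_j(x+h)+f_j(x)(1-f_j(x+h))\big]\,dv\,dt .
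\]
Integrate in $x$. For fixed $y=x+h$ the admissible $(t,v)$ have measure at most $2\eta D_j(y)$. So the first term contributes at most $C\eta\beta/T$.

For the second term divide the segment into $p:=\lceil T/\sigma\rceil$ steps $h/p\in C_j\cap B_{3\sigma}$. One of the steps leaves $E_j$, and it is an inversion by \eqref{eq:inv}. On such steps $G\ge c\sigma^{-2}$. Summing over the steps and changing variable from $h$ to $h/p$, we bound this contribution by $CT^{-1}p^3\sigma^2\cI\le CT^2\cI/\sigma$.
\end{proof}

\begin{lemma}[Estimate away from the arms]\label{lem:off}
Let $0<\eta\le1$ and $\tau=p\vartheta\le\eta/4$, with $p$ a positive integer. Then
\[
\gamma(\cD_\eta)\le Cp\,\cI+C(2\beta/\eta)^{2/(1+\cos\tau)}.
\]
\end{lemma}

\begin{proof}
Suppose $X\in\cD_\eta\cap C_i\cap E_j$. The arc $X_t$, $0\le t\le\tau$, has velocity $-X\sin t+W\cos t$. We distinguish two cases.

If $X\in-C_j$, consider $W\in C_j\cap B_1$. The velocity stays in $C_j$, and $D_j(X_\tau)\ge\eta\cos\tau-\sin\tau\ge\eta/2$. So either $X_\tau\in\cD_{\eta/2}$, or one of the $p$ steps $(X_{m\vartheta},X_{(m+1)\vartheta})$ leaves $E_j$ and is an inversion.

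Otherwise, up to a null set, $X\cdot a_j$ is the middle one of the three numbers $X\cdot a_m$. Then $D_m(X)\ge\eta$ for both $m\ne i$. Consider $W\in(-C_i)\cap B_1$. The velocity stays in $-C_i$, and $D_m(X_\tau)\ge\eta/2$ for both $m\neq i$. So either $X_\tau\in\cD_{\eta/2}$, or one of the steps enters $E_i$ and is an inversion.

In both cases the speed is at most $3(1+|X_t|)$ for every $t\in[0,\tau]$, so the inversions found are counted by $\cI$. Hence
\[
\gamma(C_1\cap B_1)\,\gamma(\cD_\eta)\le p\,\cI+\PP(X\in\cD_{\eta/2},\ X_\tau\in\cD_{\eta/2}),
\]
and (K3) gives the claim.
\end{proof}

\subsection{Gluing}\label{ss:glue}

For the arm $\Gamma_{ij}$ we set
\[
u:=\tfrac12(1+f_i-f_j),\qquad S_r:=\{z>r,\ |n|<r/25\},
\]
and $h_n$ is the $n$-component of $h$. The symbol $\sum_\Gamma$ denotes a sum over $(i,j)=(1,2),(2,3),(3,1)$, each term being written in the notation of its own arm.

\begin{proposition}\label{prop:glue}
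For every $r\in(0,1]$ there are $C_r,\sigma_r>0$ with the following property. If $\sigma\le\sigma_r$ and $f$ is a partition, there is a number $\cV_r\ge0$ such that
\begin{equation}\label{eq:glue}
\cN_\rho(f)-\cN_\rho(f_*)\ge(1-C_r\sigma^{1/4})\,\cV_r-(1+C_r\sigma^{1/4})\,\bs\beta-C_r\sigma\beta(\mathcal X_r),
\end{equation}
where $\mathcal X_r:=\{D\ge\min(|x|/10,\,r/100)\}$, and
\begin{equation}\label{eq:V}
\cV_r\ge c\,\cI,\qquad\cV_r\ge4\sum_\Gamma\iint_{(S_r\times S_r)\cap\{h_n>0\}}(u-u')_+\,G .
\end{equation}
\end{proposition}

\begin{proof}
In this proof constants may depend on $r$, and $\sigma$ is small. All cutoffs are smooth and take values in $[0,1]$.

Let $\omega$ be a radial cutoff, equal to $1$ on $B_{r/2}$ and compactly supported in $B_r$. Put $\psi:=\omega\phi$ and $\one_{\ne}:=\one_{\{f(x)\ne f(y)\}}$. By \eqref{eq:G},
\begin{equation}\label{eq:inout}
\cN_\rho(f)=\iint\psi\psi'g_\sigma\one_{\ne}+\iint(1-\omega\omega')\,G\,\one_{\ne}.
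\end{equation}

\textbf{Step 1.} The inner part. Let $b_i$ be the rotation of $a_i$ by $90^\circ$, and consider the matrix-valued measure
\[
\mathsf A:=\nabla_x\otimes\nabla_y\big[\psi\psi'\Phi(h)\big]=-\psi\psi'\nabla^2\Phi+\mathsf B,
\]
where $\mathsf B=\psi'\,\nabla\psi\otimes\nabla\Phi-\psi\,\nabla\Phi\otimes(\nabla\psi)'+\Phi\,\nabla\psi\otimes(\nabla\psi)'$. For a smooth field $b$,
\[
\iint b\cdot\mathsf Ab'=\iint\Phi(h)\,(\psi\dv b)(\psi\dv b)'\ge0 .
\]
By mollification, $\mathcal C(f):=\frac23\iint b_f\cdot\mathsf Ab_f'$ is nonnegative, where $b_f:=\sum_if_ib_i$. Since $a_{f_*}=\nabla\mu$, we have $\dv b_{f_*}=0$, and so $\mathcal C(f_*)=0$.

The integral of $\mathsf A$ in either variable vanishes. We may therefore subtract $\frac12b_f\cdot\mathsf Ab_f+\frac12b'_f\cdot\mathsf Ab'_f$ from the integrand. As $b_i-b_j=\pm\sqrt3\,a_l$, the result is
\[
\mathcal C(f)=\sum_{i\ne j}\iint\psi\psi'f_if_j'\,\partial_l^2\Phi+\mathsf e[f],\qquad
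\mathsf e_{ij}:=\tfrac23b_i\cdot\mathsf Bb_j-\tfrac13b_i\cdot\mathsf Bb_i-\tfrac13b_j\cdot\mathsf Bb_j .
\]
The pair kernel $\mathsf e$ is equivariant, vanishes outside $B_r\times B_r$, and satisfies $\mathsf e_{ii}=0$. By Lemma \ref{lem:split}(i) and $\nabla\psi(0)=0$,
\begin{equation}\label{eq:e}
|\mathsf e|\le C\sigma(|x|+|y|)\,g_\sigma,\qquad|\nabla_{\!h}\mathsf e|+|\nabla_{\!h}^2\mathsf e|\le C\sigma g_\sigma .
\end{equation}

Now use Lemma \ref{lem:split}(ii),(iii) and the identity $|f_i'-f_i|=f_i'-f_i+2f_i(1-f_i')$. We obtain
\begin{equation}\label{eq:in}
\iint\psi\psi'g_\sigma\one_{\ne}=\mathcal C(f)-\mathsf e[f]+\cV^{\rm in}+\int\ell^{\rm in}_f\,dx,
\end{equation}
where
\begin{align*}
\cV^{\rm in}&:=4\sum_i\int_{C_i}d\alpha_i(h)\int\psi\psi'f_i(1-f_i')\,dx,\\
\ell^{\rm in}_i(x)&:=2\psi(x)\int_{C_i}\big(\psi(x-h)-\psi(x+h)\big)\,d\alpha_i(h).
\end{align*}
Clearly $\cV^{\rm in}=0$ for $f=f_*$. By Lemma \ref{lem:split}(iv), with an error supported in $B_r$,
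\begin{equation}\label{eq:lin}
\ell^{\rm in}_i=-\frac{\bs}{\sqrt3}\,\partial_i(\omega^2\gamma)+O(\sigma^3)\qquad\text{in }C^1.
\end{equation}

\textbf{Step 2.} The outer part. For each arm let $\zeta^0$ be a $0$-homogeneous cutoff, equal to $1$ within $10^\circ$ of the arm and to $0$ beyond $20^\circ$. We choose these cutoffs compatibly with the reflections. Let $\zeta$ be the product of $\zeta^0$ and a radial cutoff which vanishes on $B_{r/8}$ and equals $1$ outside $B_{r/4}$. Let $\theta$ be a cutoff on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[
\Theta:=\theta(\min(n,n'))\,\theta(-\max(n,n')),\qquad\mathsf m:=(1-\omega\omega')\,\zeta\zeta' .
\]
Then $\Theta=1$ if $|n|\le1$ or $nn'\le0$. Finally, let $\lambda$ be a cutoff in the variable $|h|^2/(r^2+|x|^2+|y|^2)$, equal to $0$ below $10^{-4}$ and to $1$ above $2\cdot10^{-4}$. We decompose
\begin{equation}\label{eq:out}
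\iint(1-\omega\omega')G\one_{\ne}=\cV^{\rm out}+\mathsf R[f]+\sum_\Gamma\iint\mathsf m\,\Theta\sgn(h_n)(u'-u)\,G,
\end{equation}
where $\mathsf R_{ij}:=\lambda(1-\omega\omega')(1-\sum_\Gamma\zeta\zeta')\,G$ for $i\ne j$, $\mathsf R_{ii}:=0$, and
\[
\cV^{\rm out}:=\sum_\Gamma\iint\mathsf m\,\big[\one_{\ne}-\Theta\sgn(h_n)(u'-u)\big]G+\iint(1-\lambda)(1-\omega\omega')\Big(1-\sum_\Gamma\zeta\zeta'\Big)G\one_{\ne}.
\]

Both integrands in $\cV^{\rm out}$ are nonnegative, and both vanish for $f=f_*$. For the first this is clear. For the second, let $x\in C_i$ and $y\in C_j$ with $|x|\ge|y|$, $\omega\omega'\ne1$ and $\zeta\zeta'\ne1$ for the arm $\Gamma_{ij}$. Then $|x|\ge r/2$, and either $|y|\le r/4$ or the two points form an angle of at least $10^\circ$. Hence $|h|\ge|x|\sin10^\circ$, and $\lambda=1$.

On the support of $\lambda$ we have $g_\sigma(h)\le\sigma^{-2}\exp(-c(r^2+|x|^2+|y|^2)/\sigma^2)$. Lemma \ref{lem:sym}(ii) with $\tau=1$ then gives
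\begin{equation}\label{eq:R}
|\mathsf R[f]-\mathsf R[f_*]|\le C\sigma^2\beta .
\end{equation}

Define $\cV_r:=\cV^{\rm in}+\cV^{\rm out}$. The square bracket in $\cV^{\rm out}$ is at least $\iota/2$. By \eqref{eq:inv} and Lemma \ref{lem:split}(iii), with an absolute constant $c$,
\begin{equation}\label{eq:Viota}
\cV_r\ge c\iint_{\{\lambda=0\}}\Big[\frac{\omega\omega'}{(1+|h|/\sigma)^2}+1-\omega\omega'\Big]\iota\,G .
\end{equation}
This implies the first inequality in \eqref{eq:V}. On $S_r\times S_r$ we have $\mathsf m=\Theta=1$, and for $h_n>0$ the square bracket in $\cV^{\rm out}$ is at least $2(u-u')_+$. Since the bracket is symmetric in $(x,y)$, the second inequality in \eqref{eq:V} follows.

\textbf{Step 3.} The linear terms. By antisymmetry, the last term in \eqref{eq:out} equals
\[
\sum_\Gamma\int(f_i-f_j)\,\Xi\,d\gamma,\qquad\Xi(x):=-\E\big[(\mathsf m\Theta)(x,\rho x+W\sin\vartheta)\,\sgn\big(W_n-n\tan\tfrac\vartheta2\big)\big].
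\]
The derivatives of $\mathsf m$ are bounded, and so are $y\cdot\nabla_y\mathsf m$ and its derivatives, because $\zeta$ is $0$-homogeneous outside a compact set. Thus
\[
\mathsf m(x,\rho x+W\sin\vartheta)=\mathsf m(x,x)+\sigma\,W\cdot\nabla_y\mathsf m(x,x)+O\big(\sigma^2(1+|W|^2)\big)
\]
uniformly in $x$, and the same expansion holds for the first derivatives in $x$. On $\{|n|\le1\}$ we have $\Theta=1$ and $\Xi$ is odd in $n$. There the expansion gives
\begin{equation}\label{eq:Xi}
2\,\Xi\,\gamma=-\bs\,\partial_n\big((1-\omega^2)\zeta^2\gamma\big)+O(\sigma^2)\,|n|\,\gamma .
\end{equation}
Furthermore $|\Xi|\le C\sigma$ everywhere. For $|n|\le3$ this follows from the expansion and the Lipschitz continuity of $\Theta$. For $|n|>3$ the condition $\Theta\ne0$ forces $|W_n|\ge c/\sigma$.

Write the sum of the linear terms in \eqref{eq:in} and \eqref{eq:out} as $\int\ell_f\,dx$. Then $|\ell_i|\le C\sigma\gamma$. Let $x\in C_i$ with $D_j(x)=n\le r/100$. Either $|x|\le r/8$, or $x$ lies within $5^\circ$ of $\Gamma_{ij}$. In both cases the other two arms do not contribute, and $\omega^2+(1-\omega^2)\zeta^2=1$ near $x$. By \eqref{eq:lin}, equivariance and \eqref{eq:Xi},
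\[
\ell_i(x)-\ell_j(x)=-\bs\,\partial_n\gamma+O(\sigma^2)\,n\gamma=(1+O(\sigma))\,\bs\,n\,\gamma .
\]
Consequently
\begin{equation}\label{eq:ell}
\int(\ell_f-\ell_{f_*})\,dx\ge-(1+C\sigma)\,\bs\beta-C\sigma\beta(\mathcal X_r).
\end{equation}

\textbf{Step 4.} The kernel $\mathsf e$. Let $L:=\sigma^{3/4}$ and $\bar x:=(x+y)/2$. Let $\omega_0$ be a radial cutoff, equal to $1$ on $B_{100}$ and supported in $B_{200}$. We split $\mathsf e=\mathsf e^1+\mathsf e^2+\mathsf e^3$ by multiplying it by
\[
\one_{\{|h|>L\}},\qquad\one_{\{|h|\le L\}}\,\omega_0(\bar x/L),\qquad\one_{\{|h|\le L\}}\,(1-\omega_0(\bar x/L)).
\]
Apply Lemma \ref{lem:sym}(ii) to $\mathsf e^1$ with $\tau=1$ and $A=\sigma^2$, and to $\mathsf e^2$ with $\tau=\sigma$ and $A=C\sigma L$. By Lemma \ref{lem:inner} and \eqref{eq:V},
\begin{equation}\label{eq:e12}
\big|(\mathsf e^1+\mathsf e^2)[f]-(\mathsf e^1+\mathsf e^2)[f_*]\big|\le C\sigma^2\beta+CL\,\beta(B_{201L})\le C\sigma^{5/4}\beta+C\sigma^{1/4}\cV_r .
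\end{equation}

To treat $\mathsf e^3$, define for the arm $\Gamma_{ij}$
\[
\mathsf s(x,h):=\zeta^0(\bar x)\,\mathsf e^3_{ji}(x,y)\quad\text{if }h_n>0,\qquad\mathsf s(x,h):=-\zeta^0(\bar x)\,\mathsf e^3_{ij}(x,y)\quad\text{if }h_n<0 .
\]
Let $\mathcal Z:=\{D\ge|x|/10\}\subset\mathcal X_r$. We claim that, for a.e.\ $(x,y)$,
\begin{equation}\label{eq:claim}
\Big|\mathsf e^3_{f(x)f(y)}-\sum_\Gamma\mathsf s\,(u'-u)\Big|\le C|\mathsf e^3|\,\big(\iota+\chi_{\mathcal Z}(x)+\chi_{\mathcal Z}(y)\big).
\end{equation}
The left side is always at most $C|\mathsf e^3|$, and it vanishes if $f(x)=f(y)$. Suppose that $\{f(x),f(y)\}=\{i,j\}$, that $|h|\le L\le|\bar x|/100$, and that $x,y\notin\mathcal Z$. Then $\bar x$ lies within $7^\circ$ of both $C_i$ and $C_j$, so $\zeta^0(\bar x)=1$ for $\Gamma_{ij}$. If moreover $\iota=0$, the left side vanishes by the definition of $\mathsf s$. This proves the claim.

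For $f=f_*$ the right side of \eqref{eq:claim} is zero. In general, by \eqref{eq:e} and \eqref{eq:Viota}, its integral is at most
\[
C\sigma(L/\sigma)^2\cV_r+C\sigma\int_{\mathcal Z\cap B_r}|x|\,dx\le C\sigma^{1/2}\cV_r+C\sigma\beta(\mathcal X_r).
\]
Finally, up to a constant independent of $f$,
\[
\sum_\Gamma\iint\mathsf s\,(u'-u)=\frac12\sum_\Gamma\int(f_i-f_j)(x)\int\big[\mathsf s(x-h,h)-\mathsf s(x,h)\big]\,dh\,dx .
\]
By \eqref{eq:e}, the second derivatives of $\mathsf s$ in $x$ are bounded by $C\sigma g_\sigma/L$. So this linear functional satisfies Lemma \ref{lem:sym}(i) with $A=C\sigma^2/L=C\sigma^{5/4}$. Hence
\begin{equation}\label{eq:e3}
|\mathsf e^3[f]-\mathsf e^3[f_*]|\le C\sigma^{5/4}\beta+C\sigma^{1/2}\cV_r+C\sigma\beta(\mathcal X_r).
\end{equation}

Write \eqref{eq:inout}, \eqref{eq:in} and \eqref{eq:out} for $f$ and for $f_*$, and subtract. Inequality \eqref{eq:glue} follows from $\mathcal C(f)\ge0=\mathcal C(f_*)$ together with \eqref{eq:R}, \eqref{eq:ell}, \eqref{eq:e12} and \eqref{eq:e3}.
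\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first prove a quantitative inequality in the plane. For a relaxed partition let
\[
\beta_f:=\sum_j\int f_j\min(D_j,1)\,d\gamma,\qquad\beta_*(f):=\min_{R\in O(2)}\beta_{f\circ R}.
\]
The functional $\beta_*$ is weakly continuous, and it vanishes only on standard partitions.

\begin{theorem}[\textbf{Planar stability}]\label{th:plane}
There exist $\rho_0\in(0,1)$ and $\Lambda,\kappa>0$ such that, for every $\rho\in[\rho_0,1)$ and every relaxed partition $f$ of $\R^2$,
\begin{equation}\label{eq:plane}
\cN_\rho(f)+\Lambda\sigma|\bar f|^2\ge\cN_\rho(f_*)+\kappa\sigma\beta_*(f).
\end{equation}
\end{theorem}

\begin{proof}
By weak density it is enough to consider partitions. If the statement fails, there are $\rho_k\to1$ and partitions $f^k$ with
\begin{equation}\label{eq:contra}
\cN_{\rho_k}(f^k)+k\sigma_k|\bar f^k|^2<\cN_{\rho_k}(f_*)+\frac{\sigma_k}k\,\beta_*(f^k).
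\end{equation}
We drop the index $k$ whenever possible, and $o(\cdot)$ refers to $k\to\infty$.

\textbf{Step 1.} Normalisation and concentration. By Lemma \ref{lem:comp}, after passing to a subsequence and applying an orthogonal map, $f^k\to f_*$ in measure. With indices modulo $3$, set
\[
d_i:=\gamma(E_{i+1}\cap C_i)-\gamma(E_i\cap C_{i+1}).
\]
The sum $d_1+d_2+d_3$ varies continuously when the partition is rotated. It has opposite signs for the rotations of $f_*$ by two small opposite angles. After rotating $f^k$ by angles tending to zero, we may therefore assume $d_1+d_2+d_3=0$. Since $\gamma(E_i)-\frac13=d_{i-1}-d_i$, this gives $|d_i|\le C|\bar f|$.

We have $\beta\to0$, and $\beta>0$ because \eqref{eq:contra} is strict. Proposition \ref{prop:glue} with $r=1$, together with \eqref{eq:contra}, yields $\cI\le C\sigma\beta$ and $k|\bar f|^2\le C\beta$. In particular
\begin{equation}\label{eq:d}
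d_i=o(\sqrt\beta).
\end{equation}
For every fixed $\eta\in(0,10^{-2}]$ we also have
\begin{equation}\label{eq:conc}
\limsup_k\frac{\beta(B_\eta)}\beta\le C\eta^{2/3},\qquad\gamma(\cD_\eta)=o(\beta).
\end{equation}
The first statement is Lemma \ref{lem:inner}. For the second, apply Lemma \ref{lem:off} with $p\vartheta\to\tau\in(0,\eta/4)$. It gives $\limsup_k\gamma(\cD_\eta)/\beta\le C\tau$, and $\tau$ is arbitrary.

For fixed $r$, \eqref{eq:conc} implies $\beta(\mathcal X_r)=o(\beta)$. Then \eqref{eq:glue} and \eqref{eq:contra} give $\cV_r\le(1+o(1))\bs\beta$. We can thus choose $r=r_k\to0$ so slowly that, with $\eta:=r/100$,
\begin{equation}\label{eq:diag}
\cV_r\le(1+o(1))\,\bs\beta,\qquad\gamma(\cD_{\eta/2})=o(\eta\beta),\qquad\beta(B_{2r})=o(\beta),\qquad\sigma=o(\eta).
\end{equation}

\textbf{Step 2.} Height functions. Fix an arm. Let $\xi(n)\in[0,1]$ be $\eta^{-1}$-Lipschitz, equal to $1$ for $|n|\le\eta$ and to $0$ for $|n|\ge2\eta$. On $\{z>r\}$ define
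\[
\tilde u:=\xi u+(1-\xi)\one_{\{n>0\}}.
\]
For $0<h_n<\sigma$ the function $(\tilde u-\tilde u')_+$ vanishes unless $x,y\in S_r$. Since $\one_{\{n>0\}}$ is nondecreasing in $n$,
\[
(\tilde u-\tilde u')_+\le(u-u')_++\frac\sigma\eta\,\chi_{\cD_{\eta/2}}(x).
\]
By \eqref{eq:diag}, the last term has $G$-integral $o(\sigma\beta)$.

We have $(\tilde u-\tilde u')_+=\int_0^1\one_{\{\tilde u>t\}}\one_{\{\tilde u'\le t\}}\,dt$. So we can choose a level set $F=\{\tilde u>t\}\subset\{z>r\}$, with $0<t<1$, for which the integral of $\chi_F(1-\chi_F')G$ over $\{z,z'>r,\ 0<h_n<\sigma\}$ is at most that of $(\tilde u-\tilde u')_+G$. The set $F$ agrees with $\{n>0\}$ where $|n|\ge2\eta$. In $S_r\setminus\cD_\eta$ it differs from $\{n>0\}$ exactly on $\cD$, and there $D=|n|$.

Let $(Z,Z_\tau)$ be one-dimensional standard Gaussians with correlation $\cos\tau$, and $c_0:=\gamma_1(0)$. For $v>0$ put
\[
V(v):=\E\Big[\one_{\{Z,Z_\vartheta>r\}}\int_\R\chi_F(Z,n)\big(1-\chi_F(Z_\vartheta,n+v)\big)\,dn\Big].
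\]
The density $G$ factorises in the variables $z$ and $n$. Therefore \eqref{eq:V} and \eqref{eq:diag} give
\begin{equation}\label{eq:Vint}
\frac{4c_0}{\sqrt{2\pi}\,\sigma}\sum_\Gamma\int_0^\sigma e^{-v^2/2\sigma^2}\,V(v)\,dv\le(1+o(1))\,\bs\beta .
\end{equation}
For $z>r$ define
\[
m(z):=\int_\R\big(\one_{\{n>0\}}-\chi_F(z,n)\big)\,dn,\qquad b(z):=\int_\R|n|\,\big|\one_{\{n>0\}}-\chi_F(z,n)\big|\,dn,
\]
and extend both by zero for $z\le r$. Then $|m|\le2\eta$ and $b\ge m^2/2$.

Every point of $\cD$ outside $B_{2r}\cup\cD_\eta$ lies in one of the three half-strips $S_r$. By \eqref{eq:diag}, \eqref{eq:sqrt} and $|\gamma_1(n)-c_0|\le Cn^2$, we obtain
\begin{equation}\label{eq:bd}
\beta=c_0\sum_\Gamma\int b\,d\gamma_1+o(\beta),\qquad d_i=c_0\int m\,d\gamma_1+o(\sqrt\beta),
\end{equation}
where the second relation refers to the arm $\Gamma_{i,i+1}$.

We next show that $b$ can be replaced by $m^2/2$. Let
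\[
J(z,z'):=\iint_{\{n<n'\}}\chi_F(z,n)\big(1-\chi_F(z',n')\big)\,dn\,dn' .
\]
Splitting the integrals according to the signs of $n$ and $n'$, one finds
\[
J(z,z')+J(z',z)=b(z)+b(z')-m(z)m(z')\ge b(z)-\tfrac12m(z)^2 .
\]
For $z>r$ we have $\PP(Z_\vartheta>r\,|\,Z=z)\ge1/3$, and $V$ vanishes beyond $4\eta$. Hence
\[
\int\big(b-\tfrac12m^2\big)\,d\gamma_1\le C\int_0^{4\eta}V\,dv .
\]
For odd $p$ we have $V(pv)\le pV(v)$. To see this, take $p$ steps of height $v$ which alternate between the slices $Z$ and $Z_\vartheta$. Choose an odd $p\in[4\eta/\sigma,4\eta/\sigma+2]$. By \eqref{eq:Vint},
\[
\int_0^{4\eta}V\,dv\le p^2\int_0^\sigma V\,dv\le Cp^2\sigma^2\beta\le C\eta^2\beta .
\]
Setting $w^k:=m/\sqrt\beta$ for each arm, we conclude from \eqref{eq:bd} and \eqref{eq:d} that
\begin{equation}\label{eq:norm}
\frac{c_0}2\sum_\Gamma\int_0^\infty(w^k)^2\,d\gamma_1\to1,\qquad\int_0^\infty w^k\,d\gamma_1\to0\quad\text{on each arm}.
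\end{equation}

\textbf{Step 3.} The limit inequality. We have
\[
\int_\R\big(\chi_F(z,n)-\chi_F(z',n+v)\big)\,dn=m(z')-m(z)-v .
\]
As $Z$ and $Z_\vartheta$ are exchangeable, it follows that
\[
V(v)\ge\tfrac12\,\E\big[\one_{\{Z,Z_\vartheta>r\}}\big(|m(Z_\vartheta)-m(Z)|-v\big)_+\big].
\]
Fix $\tau\in(0,\pi/2)$, and choose integers $p=p_k$ with $\tau_k:=p\vartheta\to\tau$. If $Z>r$ and $Z_{\tau_k}>r$, then the sinusoid $t\mapsto Z_t$ stays above $r$ on $[0,\tau_k]$. The triangle inequality over $p$ steps gives
\[
\E\big[\one_{\{Z,Z_{\tau_k}>r\}}\big(|m(Z_{\tau_k})-m(Z)|-pv\big)_+\big]\le2p\,V(v).
\]
Integrate over $0<v<\sigma\sqrt\eta$. For large $k$ we have $p\sigma\sqrt\eta\ge4\eta\ge|m(Z_{\tau_k})-m(Z)|$. Therefore
\[
\beta\,q_k\le4p^2\int_0^{\sigma\sqrt\eta}V\,dv,\qquad q_k:=\E\big[\one_{\{Z,Z_{\tau_k}>r\}}\big(w^k(Z_{\tau_k})-w^k(Z)\big)^2\big].
\]
Insert this in \eqref{eq:Vint}. Since $p\sigma\to\tau$ and $\bs=2\sigma/\sqrt{2\pi}$, we get
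\begin{equation}\label{eq:qk}
\limsup_k\frac{c_0}{2\tau^2}\sum_\Gamma q_k\le1 .
\end{equation}

Pass to a subsequence, independent of $\tau$, such that $w^k\rightharpoonup w$ in $L^2(\gamma_1)$ on each arm. We can write
\[
q_k=2\int(w^k)^2\,\PP(Z_{\tau_k}>r\,|\,Z=z)\,d\gamma_1-2\langle w^k,U_{\cos\tau_k}w^k\rangle .
\]
The conditional probability converges uniformly to $\PP(Z_\tau>0\,|\,Z=z)$, which is at least $1/2$ for $z>0$. The operators $U_{\cos\tau_k}$ converge in norm to a compact operator. Hence
\[
q_k\ge Q_\tau(w)+\|w^k-w\|^2_{L^2(\gamma_1)}+o(1),\qquad Q_\tau(w):=\E\big[\one_{\{Z,Z_\tau>0\}}(w(Z_\tau)-w(Z))^2\big].
\]
As $\tau$ is arbitrarily small, \eqref{eq:qk} shows that $w^k\to w$ strongly. It also shows that $\frac{c_0}2\sum_\Gamma Q_\tau(w)\le\tau^2$ for every $\tau\in(0,\pi/2)$.

Write $Z_\tau=Z\cos\tau+W\sin\tau$ and let $\varphi\in C_c^\infty(0,\infty)$. By rotation invariance, as in Lemma \ref{lem:comp},
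\[
\frac1\tau\,\E\big[\one_{\{Z_\tau>0\}}(w(Z_\tau)-w(Z))\,\varphi(Z)W\big]\to-\int w\,(\dot\varphi-z\varphi)\,d\gamma_1\qquad\text{as }\tau\to0 .
\]
By the Cauchy--Schwarz inequality, $w$ has a weak derivative $\dot w$ on $(0,\infty)$, and $\int_0^\infty\dot w^2d\gamma_1\le\liminf_{\tau\to0}Q_\tau(w)/\tau^2$. Together with \eqref{eq:norm}, this yields
\[
\sum_\Gamma\int_0^\infty\dot w^2\,d\gamma_1\le\frac2{c_0}=\sum_\Gamma\int_0^\infty w^2\,d\gamma_1,\qquad\int_0^\infty w\,d\gamma_1=0\quad\text{on each arm}.
\]
On the other hand, the even extension of each $w$ is orthogonal to $1$ and to $z$ in $L^2(\gamma_1)$. Its Hermite expansion then gives $\int_0^\infty\dot w^2d\gamma_1\ge2\int_0^\infty w^2d\gamma_1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\nu$ be as in Lemma \ref{lem:red}. Suppose that, for some $\Lambda',\kappa'>0$, all relaxed partitions of the plane satisfy
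\begin{equation}\label{eq:nu}
\int\cN_\rho(f)\,d\nu+\Lambda'|\bar f|^2\ge\int\cN_\rho(f_*)\,d\nu+\kappa'\beta_*(f).
\end{equation}
By Lemma \ref{lem:red}, the minimisers of the left side in $\R^N$ are planar. By \eqref{eq:nu}, they are exactly the standard partitions. In particular, standard partitions are the only minimisers of $\int\cN_\rho\,d\nu$ under the constraint $\bar f=0$.

\textbf{Noise sensitivity.} For $\rho\ge\rho_0$, Theorem \ref{th:plane} is \eqref{eq:nu} with $\nu=\delta_\rho$. This proves \eqref{eq:main1} and its equality case.

\textbf{Fractional perimeter.} Let $t_0:=-\log\rho_0$ and $s\ge1/2$. For $\rho=e^{-t}$ we have $\sigma=\sqrt{2\sinh t}\ge\sqrt t$. Apply Lemma \ref{lem:sym}(iii) to the maps $f\circ R$ and use weak density. This gives a constant $C_0$ such that, in the plane,
\[
\int_{t_0}^\infty\big(\cN_{e^{-t}}(f)-\cN_{e^{-t}}(f_*)\big)\frac{dt}{t^{1+s/2}}\ge-C_0\,\beta_*(f).
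\]
On the other hand,
\[
\kappa\int_0^{t_0}\frac{\sigma\,dt}{t^{1+s/2}}\ge\frac{2\kappa}{1-s}\,t_0^{(1-s)/2},
\]
and the right side exceeds $C_0$ for all $s\in[s_0,1)$, if $s_0$ is close enough to $1$.

Fix such an $s$, and choose $t_1\in(0,t_0)$ with $\kappa\int_{t_1}^{t_0}\sigma t^{-1-s/2}dt>C_0$. Integrating \eqref{eq:plane} over $(t_1,t_0)$, we obtain \eqref{eq:nu} for the image $\nu$ of the measure $t^{-1-s/2}dt$ on $(t_1,\infty)$ under $t\mapsto e^{-t}$. Therefore, under the constraint $\bar f=0$, the part $t>t_1$ of the integral in \eqref{eq:sub} is minimised exactly by standard partitions. The part $t<t_1$ is minimised by them too, by \eqref{eq:main1}, and it is finite for $f_*$ by (K2). This proves \eqref{eq:main2} and its equality case.
\end{proof}

\section{Minimality of the triple junction}\label{sec:euclid}

In Euclidean space no weight is present, and Lemma \ref{lem:split} applies without error terms. Recall that
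\[
\sum_iP_s(E_i;\Omega)=\iint_{\R^{2N}\setminus(\Omega^c\times\Omega^c)}\frac{\one_{\{f(x)\ne f(y)\}}}{|x-y|^{N+s}}\,dx\,dy .
\]
This quantity is finite for $f=f_*$.

\begin{proof}[Proof of Theorem \ref{th:euclid}]
Multiply $g_\sigma$, $\Phi$ and $\alpha_i$ by the centred Gaussian density with covariance $\sigma^2\mathrm{Id}$ in the last $N-2$ variables. Replace $C_i$ by $C_i\times\R^{N-2}$, and keep the same notation. Then $\Phi$ is still positive definite, and Lemma \ref{lem:split}(ii) still holds. The kernel $|h|^{-N-s}$ is a positive multiple of $\int_0^\infty g_\sigma(h)\sigma^{-1-s}d\sigma$. So it suffices to prove that, for each $\sigma$,
\[
\Delta_\sigma:=\iint g_\sigma(h)\big[\one_{\{f(x)\ne f(y)\}}-\one_{\{f_*(x)\ne f_*(y)\}}\big]\,dx\,dy\ge0,
\]
with equality only if $f=f_*$ a.e.

Let $b_f$ be as in the proof of Proposition \ref{prop:glue}, and let $v:=b_f-b_{f_*}$. This field is bounded and compactly supported. By Lemma \ref{lem:split}(ii), $\Delta_\sigma$ is the sum of a term containing $\Phi$ and a term containing the $\alpha_i$.

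Since $b_i-b_j=\pm\sqrt3\,a_l$ and $\int\nabla^2\Phi=0$, the first term equals
\[
-\frac23\iint v(x)\cdot\nabla^2\Phi(h)\,v(y)-\frac43\iint v(x)\cdot\nabla^2\Phi(h)\,b_{f_*}(y).
\]
The second integral vanishes, because $\dv b_{f_*}=0$. What remains is $\frac23(2\pi)^{-N}\int\widehat\Phi(\xi)\,|\xi\cdot\widehat v(\xi)|^2d\xi$, which is nonnegative.

In the term containing the $\alpha_i$ we use $|f_i'-f_i|=f_i'-f_i+2f_i(1-f'_i)$. The linear part integrates to zero, because $f_i-\chi_{C_i}$ has compact support. We obtain
\[
\Delta_\sigma\ge4\sum_i\int_{C_i}d\alpha_i(h)\int f_i(x)\big(1-f_i(x+h)\big)\,dx\ge0 .
\]
If $\Delta_\sigma=0$, Lemma \ref{lem:split}(iii) shows that $x+C_i\subset E_i$, up to a null set, for a.e.\ $x\in E_i$. For $x\notin\overline{C_i}$ the set $(x+C_i)\setminus C_i$ has infinite measure, whereas $E_i\setminus C_i$ is bounded. Hence $E_i\subset C_i$ up to a null set for every $i$, and $f=f_*$ a.e.
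\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} L. Ambrosio, G. De Philippis, L. Martinazzi, \emph{Gamma-convergence of nonlocal perimeter functionals}, Manuscripta Math. 134 (2011).

\bibitem{Bo} C. Borell, \emph{Geometric bounds on the Ornstein--Uhlenbeck velocity process}, Z. Wahrsch. Verw. Gebiete 70 (1985).

\bibitem{Ca} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CCLP} A. Carbotti, S. Cito, D. A. La Manna, D. Pallara, \emph{Gamma-convergence of fractional Gaussian perimeter}, arXiv:2103.16598.

\bibitem{CN} A. Cesaroni, M. Novaga, \emph{Nonlocal minimal clusters in the plane}, Nonlinear Anal. 199 (2020).

\bibitem{CM} M. Colombo, F. Maggi, \emph{Existence and almost everywhere regularity of isoperimetric clusters for fractional perimeters}, Nonlinear Anal. 153 (2017).

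\bibitem{H14} S. Heilman, \emph{Euclidean partitions optimizing noise stability}, Electron. J. Probab. 19 (2014).

\bibitem{H26} S. Heilman, \emph{Sharp hardness for MAX-3-CUT and Quantum MAX-CUT}, arXiv:2608.00333.

\bibitem{HMN} S. Heilman, E. Mossel, J. Neeman, \emph{Standard simplices and pluralities are not the most noise stable}, Israel J. Math. 213 (2016).

\bibitem{HT} S. Heilman, A. Tarter, \emph{Three candidate plurality is stablest for small correlations}, Forum Math. Sigma 9 (2021).

\bibitem{IM} M. Isaksson, E. Mossel, \emph{Maximally stable Gaussian partitions with discrete applications}, Israel J. Math. 189 (2012).

\bibitem{KKMO} S. Khot, G. Kindler, E. Mossel, R. O'Donnell, \emph{Optimal inapproximability results for MAX-CUT and other 2-variable CSPs?}, SIAM J. Comput. 37 (2007).

\bibitem{KKO} G. Kindler, N. Kirshner, R. O'Donnell, \emph{Gaussian noise sensitivity and Fourier tails}, Israel J. Math. 225 (2018).

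\bibitem{LM} G. Lawlor, F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

\bibitem{Le} M. Ledoux, \emph{Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space}, Bull. Sci. Math. 118 (1994).

\bibitem{MN} E. Milman, J. Neeman, \emph{The Gaussian double-bubble and multi-bubble conjectures}, Ann. of Math. 195 (2022), 89--206.

\bibitem{NPS} M. Novaga, D. Pallara, Y. Sire, \emph{A fractional isoperimetric problem in the Wiener space}, J. Anal. Math. 134 (2018).

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Pa} V. Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020).

\end{thebibliography}

\end{document}
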